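\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Top}{\mathrm{Top}}

\title[Splitting theorems]{Some splitting theorems up to bounded distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a closed manifold whose universal cover is bi-Lipschitz homeomorphic to a
complete manifold of non-negative Ricci curvature, we show that a finite cover
is homotopy equivalent to the product of a torus and a simply connected
complex. When the second factor has dimension at least five, a finite cover is
diffeomorphic to the product of a torus and a simply connected manifold. Thus,
in this range, the topological conclusion of the Cheeger--Gromoll theorem does
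not require the curvature hypothesis to be invariant under deck
transformations. The main step applies to all polycyclic fundamental groups,
where it characterises virtual products by a Lipschitz property of the
universal cover.
\end{abstract}

\maketitle

\section{Introduction}
In~\cite{CG1,CG2}, Cheeger and Gromoll show that a closed manifold of
non-negative Ricci curvature has a finite cover diffeomorphic to $T^k\times F$
with $F$ simply connected. Their proof relies on the deck transformations being
isometries of the universal cover. In~\cite{BW,ABW}, Attie, Block, and
Weinberger ask how much of the topology of a closed manifold is remembered when
the universal cover is known only up to bounded distortion. For amenable
fundamental groups they find that information on Pontryagin classes and on the
$\hat A$-genus can be averaged down to the closed manifold, and that amenability
is essential (see also Whyte~\cite{W}). Shalom~\cite{Sh} and Sauer~\cite{Sa}
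treat the real cohomology of quasi-isometric nilpotent groups by averaging.
Attie~\cite{A} applies surgery to classify open manifolds of bounded geometry
modelled on $\R^k\times F$. Averaging, however, is a linear operation, whereas
being a product is not detected by cohomology or by characteristic classes.
These results therefore leave open whether the Cheeger--Gromoll splitting is a
property of the bi-Lipschitz class of the universal cover. We have not seen the
question posed in print, and we know of no earlier answer.

Here we show that it is. Let $M$ be a closed $n$-manifold whose universal cover
is bi-Lipschitz homeomorphic to a complete manifold of non-negative Ricci
curvature. Then a finite cover of $M$ is homotopy equivalent to the product of a
torus $T^k$ and a simply connected complex. If $n-k\geq5$, then a finite cover
is diffeomorphic to the product of $T^k$ and a simply connected manifold
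(Theorem~\ref{ricci}). For $n-k\leq4$ we obtain only the homotopy statement, and
in no dimension do we claim that the simply connected factor has a smooth metric
of non-negative Ricci curvature. The homotopy statement comes from a criterion
valid for all polycyclic groups (Theorem~\ref{criterion}). The point is that the
obstructions to trivialising a fibration, taken in the right order, are
rationally independent of all earlier choices, so each can be averaged
separately.

Several ingredients are borrowed. Passing to a compact space of limits with an
invariant measure is as in~\cite{Sh,Sa}. That a linear retraction can control
non-linear obstructions is a theme of~\cite{CPRW,MSZ}. Removing torsion
obstructions by covers of a torus goes back to~\cite{HW,K}, and is applied to
non-negative curvature in~\cite{BK}.

Throughout, $M$ is a closed connected smooth $n$-manifold with fundamental
group~$\pi$, and $N$ is its universal cover with a lifted Riemannian metric. The
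group $\pi$ acts on $N$ on the left. Spaces of maps have the compact-open
topology.

\section{Sphere bundles and a Massey product}\label{examples}
We begin with three examples that delimit what can be true. Let $B$ be a closed
aspherical manifold and $L\to B$ a Hermitian line bundle whose real Chern class
$e$ satisfies $e^2\neq0$. Let $M$ be the unit sphere bundle of $L\oplus\R$. If
$x$ is the Euler class of the vertical tangent bundle, then
$$H^*(M;\R)=H^*(B;\R)[x]/(x^2-e^2).$$
A class of degree two that is non-zero on $\pi_2(M)$ has the form $\lambda x+b$
with $\lambda\neq0$, and its square
$$(\lambda^2e^2+b^2)+2\lambda\,bx$$
never vanishes. The same holds on every finite cover. Hence no finite cover of
$M$ is homotopy equivalent to the product of an aspherical complex with~$S^2$.

Firstly, take $B=T^4$. Then $N$ is diffeomorphic to $\R^4\times S^2$ and also
quasi-isometric to it. So neither of these properties implies a splitting.

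Secondly, take $B=\Sigma\times\Sigma$ for a closed hyperbolic surface $\Sigma$,
and let $L$ be the tensor product of the two tangent line bundles. The
orientation-preserving affine group of the line acts simply transitively on the
hyperbolic plane~$\mathbb{H}^2$. The square of this group acts on the pull-back
of $L$ preserving the Levi-Civita connection, and an invariant unit section has
bounded covariant derivative. This section identifies $N$ with
$\mathbb{H}^2\times\mathbb{H}^2\times S^2$ by a bi-Lipschitz diffeomorphism. So
some hypothesis on $\pi$ is needed.

Thirdly, let $K=S^2\vee S^2\vee S^3$, with $\alpha,\beta$ the inclusions of the
two $2$-spheres. Form $X$ from $T^2\times K$ by adding the Whitehead product
$[\alpha,[\alpha,\beta]]$ to the attaching map of the $5$-cell. The cellular
chains of the universal cover and the cup products are unchanged. Thus the
universal cover of $X$ is homotopy equivalent to $K$, and $X$ has the cohomology
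ring of $T^2\times K$. But $X$ maps to
$(S^2\vee S^2)\cup_{[\alpha,[\alpha,\beta]]}e^5$ with degree one on the top
cell. So on $X$, and on its finite covers, there is a non-zero triple Massey
product of classes of degree two, with zero indeterminacy. On $T^2\times K$,
which is formal, there is none. The boundary of a regular neighbourhood of $X$
in a Euclidean space of high dimension is therefore a closed manifold with the
real cohomology ring and Pontryagin classes of a product with $T^2$, although no
finite cover is homotopy equivalent to such a product. A splitting theorem
cannot be proved by comparing these invariants.

\section{Averaging}\label{averaging}
Let $B=E/\pi$ be a finite aspherical complex, with $\pi$ acting on the right on
its universal cover~$E$. For a right $\pi$-space $\Omega$ write
$$q:B_\Omega=(E\times\Omega)/\pi\longrightarrow B$$
for the associated bundle. We need averaging only in the following standard form.

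\begin{theorem}\label{transfer}
Suppose that $\pi$ is amenable, that $\Omega$ is non-empty, compact, and
Hausdorff, and that $V$ is a rational vector space. If $x:B\to K(V,j)$ is a map
such that $x\circ q$ is null-homotopic, then $x$ represents zero in $H^j(B;V)$.
\end{theorem}

\begin{proof}
Since $B$ is finite, $H^j(B;V)=H^j(B;\Q)\otimes V$. Composing with linear maps
$V\to\Q\subset\R$, we may suppose that $V=\R$. Then $q^*x$ vanishes in the
cohomology of the constant sheaf on~$B_\Omega$.

Let $\mathcal{C}$ be the sheaf on $B_\Omega$ which, in a local trivialisation
$U\times\Omega$, is the inverse image of the sheaf of continuous real functions
on~$\Omega$. Its restriction to each fibre is soft. By proper base change,
$R^iq_*\mathcal{C}=0$ for $i>0$, and $q_*\mathcal{C}$ is the local system with
fibre~$C(\Omega)$. By amenability there is an invariant probability measure
on~$\Omega$. Integration against it is the last arrow in
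$$H^j(B;\R)\xrightarrow{\,q^*\,}H^j(B_\Omega;\R)\to H^j(B_\Omega;\mathcal{C})
=H^j(B;C(\Omega))\to H^j(B;\R).$$
This composition is induced by $\R\to C(\Omega)\to\R$, and so is the identity.
\end{proof}

Now suppose that $\pi$ is poly-$\Z$. Such a group is amenable and has a finite
classifying complex~$B$. It is also good in the sense of
Serre~\cite[I.2.6]{Se}, so every class of positive degree on $B$ with finite
coefficients vanishes on some finite cover. We record a consequence, valid for
any abelian group $A$ and any $j\geq2$:
\begin{equation}\label{good}
\begin{array}{l}
\mbox{a class in $H^j(B;A)$ that vanishes in $H^j(B;A\otimes\Q)$}\\
\mbox{vanishes on some finite cover of $B$.}
\end{array}
\end{equation}
Indeed, the cohomology of $B$ commutes with direct limits of coefficients. The
class is therefore torsion, and it comes from a torsion class with finitely
generated coefficients. We may thus take $A$ to be cyclic. If $A$ is finite we
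are done. If $A=\Z$, then the class is the Bockstein of a class of degree $j-1$
with finite coefficients.

\section{Compact invariant sets in a monoid}\label{monoid}
An amenable group that preserves a compact set preserves a measure. When the
compact set lies in a monoid, the measure can be exchanged for a homotopy fixed
point. Recall that a topological monoid $\GG$ is {\em grouplike\/} if
$\pi_0\GG$ is a group.

\begin{theorem}\label{fixed}
Let $\GG$ be a grouplike Hausdorff topological monoid with the homotopy type of
a CW complex. Let $\pi$ be virtually polycyclic and let $\pi\to\GG$ be a
homomorphism. Suppose that some non-empty compact set $\Omega\subset\GG$ is
invariant under right multiplication by~$\pi$. Then there are a poly-$\Z$
subgroup $\pi'$ of finite index, with finite classifying complex $E/\pi'$, and a
continuous map $s:E\to\GG$ such that
$$s(e\gamma)=s(e)\gamma\quad\mbox{for all }e\in E,\ \gamma\in\pi'.$$
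\end{theorem}

\begin{proof}
The path components of $\GG$ are open, so $\Omega$ meets only finitely many of
them. Since $\pi_0\GG$ is a group, the image of $\pi$ in $\pi_0\GG$ is finite.
Passing to a subgroup of finite index, we may suppose that $\pi$ is poly-$\Z$
and maps into the identity component~$\GG_1$. Multiplying $\Omega$ on the left
and then intersecting with $\GG_1$, we may also suppose that
$\Omega\subset\GG_1$. These properties persist on further subgroups of finite
index.

Write $B=E/\pi$, and consider the bundle
$$P=(E\times\GG_1)/\pi\longrightarrow B.$$
Its sections are the maps $s$ that we seek, and it contains $B_\Omega$. Its
fibre and base have the homotopy type of CW complexes, and hence so does
$P$~\cite{Sc}. Let $W$ be the classifying space of $\GG_1$, formed with the
thick geometric realisation, and let $c:B\to W$ be induced by $\pi\to\GG_1$.
Then $W$ is simply connected, and $P$ is weakly equivalent over $B$ to the
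homotopy fibre of $c$ (see \cite[\S7]{Ma} and~\cite{Sg}). It therefore suffices
to show that $c$ becomes null-homotopic on a finite cover of~$B$.

Let $W\langle j\rangle$ be the $(j-1)$-connected cover of $W$, so that
$W\langle2\rangle=W$. Put $A=\pi_jW$ and let $\iota\in H^j(W\langle j\rangle;A)$
be the fundamental class. Suppose inductively that $c$ lifts to
$c_j:B\to W\langle j\rangle$. The obstruction to lifting $c_j$ further is
$$o=c_j^*\iota\in H^j(B;A).$$
The composition $P\to B\to W$ is null-homotopic. So
$P\to B\to W\langle j\rangle$ factors, up to homotopy, through the homotopy
fibre $\Phi$ of $W\langle j\rangle\to W$. Now $\Phi$ is the loop space of the
$(j-1)$st Postnikov section of~$W$, in other words a Postnikov section of the
loop space of~$W$. Up to sign, the restriction of $\iota$ to $\Phi$ is the next
$k$-invariant of this loop space. By the Cartan--Serre theorem
\cite[Appendix]{MM}, the $k$-invariants of a connected $H$-space vanish
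rationally.

It follows that the image of $o$ in $H^j(B;A\otimes\Q)$ pulls back to zero
on~$P$. Since $P$ has the homotopy type of a CW complex, the corresponding map
$P\to K(A\otimes\Q,j)$ is null-homotopic, and so is its restriction
to~$B_\Omega$. By Theorem~\ref{transfer}, the class $o$ vanishes rationally
on~$B$. By~(\ref{good}) it vanishes on a finite cover, and on this cover $c$
lifts to $W\langle j+1\rangle$. Once $j$ exceeds the dimension of $B$, the lift
is null-homotopic.
\end{proof}

\section{Polycyclic fundamental groups}\label{polycyclic}
We apply Theorem~\ref{fixed} to the deck transformations, regarded as
self-equivalences of~$N$. For use in \S\ref{euclidean} we carry along a map
$t:M\to Z$ to a CW complex, and write $\tilde t:N\to Z$ for its composition with
the covering map. Assume that $N$ is homotopy equivalent to a finite complex.

Let $\GG(t)$ be the space of pairs $(\phi,\alpha)$, where $\phi:N\to N$ is a
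homotopy equivalence and $\alpha$ is a Moore homotopy (one of arbitrary length)
from $\tilde t$ to $\tilde t\phi$. Define
$$(\phi,\alpha)(\psi,\beta)=(\phi\psi,\ \beta\mbox{ followed by }\alpha\psi).$$
As $N$ is locally compact, this makes $\GG(t)$ a topological monoid. It is
grouplike, because a homotopy equivalence over $Z$ has a homotopy inverse
over~$Z$. The spaces $\Map(N,N)$ and $\Map(N,Z)$ are homotopy equivalent to
spaces of maps from a finite complex, and $\GG(t)$ is a union of components of a
homotopy fibre of $\Map(N,N)\to\Map(N,Z)$. By~\cite{Mi}, all three spaces have
the homotopy type of CW complexes. Each $\gamma\in\pi$ satisfies
$\tilde t\gamma=\tilde t$, so the homotopy of length zero gives a homomorphism
$\pi\to\GG(t)$. Right multiplication by $\gamma$ is precomposition
with~$\gamma$.

Suppose that $s:E\to\GG(t)$ is as in Theorem~\ref{fixed}, and write
$s(e)=(\phi_e,\alpha_e)$. Put $B=E/\pi'$ and $M'=N/\pi'$. The map
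$(e,m)\mapsto\phi_e(m)$ descends to
$$\rho:E\times_{\pi'}N\longrightarrow N$$
and is a homotopy equivalence on each fibre over~$B$. Together with the
projection to $B$, it is thus a homotopy equivalence onto $B\times N$. The
$\alpha_e$ assemble to a homotopy from $t$ to $\tilde t\rho$. Finally,
$E\times_{\pi'}N\to M'$ has contractible fibres and is a homotopy equivalence.
This proves the following.

\begin{theorem}\label{withclasses}
Suppose that $\pi$ is virtually polycyclic, that $N$ is homotopy equivalent to a
finite complex, and that $\GG(t)$ has a non-empty compact $\pi$-invariant
subset. Then there are a finite cover $M'$ of $M$, a finite aspherical complex
$B$, and a homotopy equivalence
$$(u,\rho):M'\longrightarrow B\times N$$
such that $\tilde t\rho$ is homotopic to the pull-back of $t$ to~$M'$.
\end{theorem}

Already with $Z$ a point, this gives a criterion for splitting. Notice that the
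homotopy in (i) below is not required to be controlled in any way.

\begin{theorem}\label{criterion}
If $\pi$ is virtually polycyclic, then the following are equivalent.
\begin{itemize}
\item[(i)] The identity of $N$ is homotopic to a Lipschitz map with bounded
image.
\item[(ii)] A finite cover of $M$ is homotopy equivalent to the product of a
finite aspherical complex and a finite simply connected complex.
\end{itemize}
\end{theorem}

\begin{proof}
Let $r$ be a map as in~(i). Then $N$ is dominated by a compact submanifold.
Being simply connected, it is homotopy equivalent to a finite complex. The maps
$r\gamma$, for $\gamma\in\pi$, are uniformly Lipschitz and take values in one
compact set. By the Arzel\`a--Ascoli theorem their closure in $\Map(N,N)$ is
compact. It consists of homotopy equivalences, since the path components of
$\Map(N,N)$ are open and closed. Theorem~\ref{withclasses} now gives~(ii).

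Conversely, if $M'\simeq B\times K$ as in (ii), then $N\to M'\to K$ is a
homotopy equivalence. Choose a homotopy inverse $K\to N$, and approximate
$M'\to K\to N$ by a smooth map. Its composition with $N\to M'$ is the required
map.
\end{proof}

Condition (i) depends only on the bi-Lipschitz class of~$N$. The second example
of \S\ref{examples} satisfies (i) but not~(ii), so the hypothesis on $\pi$
cannot be dropped. It is enough, however, to impose it on a model. A finitely
generated group quasi-isometric to a virtually nilpotent group is virtually
nilpotent~\cite{G}. The same statement with `polycyclic' in place of `nilpotent'
is the main result of the recent preprint~\cite{O}. Consequently, a closed
manifold satisfies (ii) whenever its universal cover is bi-Lipschitz
homeomorphic to that of a closed manifold satisfying (ii) with virtually
nilpotent fundamental group, or, granting~\cite{O}, with virtually polycyclic
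fundamental group.

\section{Products with Euclidean space}\label{euclidean}
In this section we suppose that there is an $L$-bi-Lipschitz homeomorphism
\begin{equation}\label{product}
h_0:N\longrightarrow\R^k\times Y,
\end{equation}
where $Y$ is a compact metric space. Then $\pi$ is quasi-isometric to $\R^k$,
and so contains $\Z^k$ with finite index~\cite{G,Sh}. The projection onto
$\{0\}\times Y$ verifies condition (i) of Theorem~\ref{criterion}, so a finite
cover of $M$ is homotopy equivalent to $T^k\times Y$. To improve this to a
diffeomorphism, we must choose the homotopy equivalence so as to respect
Pontryagin classes. Accordingly, let
$$t:M\longrightarrow Z=\prod_{4\leq4i\leq n}K(\Q,4i)$$
represent the rational Pontryagin classes of~$M$.

\begin{theorem}\label{pontryagin}
Under the assumption {\rm(\ref{product})}, the monoid $\GG(t)$ has a non-empty
compact $\pi$-invariant subset.
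\end{theorem}

\begin{proof}
Consider all $L$-bi-Lipschitz homeomorphisms $h=(a,y):N\to\R^k\times Y$, modulo
translations of~$\R^k$. Normalising $a$ to vanish at a base point and applying
the Arzel\`a--Ascoli theorem to $h$ and $h^{-1}$, we see that they form a
compact metrisable space $\Omega_0$. The group $\pi$ acts on it by
precomposition. It is convenient to make this space zero-dimensional. Choose a
continuous surjection $\kappa$ from a Cantor set $C$ onto $\Omega_0$, and put
$$\Omega=\{(c_\gamma)\in C^\pi:\kappa(c_\gamma)=\kappa(c_1)\gamma
\mbox{ for all }\gamma\in\pi\}.$$
With the shift action, $\Omega$ is a compact zero-dimensional $\pi$-space
mapping equivariantly onto~$\Omega_0$.

For $\omega\in\Omega$ lying over the class of $h=(a,y)$, and for $m,m'\in N$,
define
$$\phi_\omega(m)=h_0^{-1}\big(0,y(m)\big),\qquad
\psi_{\omega,m}(m')=h_0^{-1}\big(a(m')-a(m),\,y(m')\big).$$
These do not depend on the choice of $h$ in its class. The map $\phi_\omega$ is
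a homotopy equivalence, and $\psi_{\omega,m}$ is a homeomorphism of $N$ taking
$m$ to $\phi_\omega(m)$. Moreover,
\begin{equation}\label{equivariance}
\phi_{\omega\gamma}=\phi_\omega\circ\gamma\quad\mbox{and}\quad
\psi_{\omega\gamma,m}=\psi_{\omega,\gamma m}\circ\gamma.
\end{equation}
The space $X=\Omega\times_\pi N$ is compact, metrisable, and finite-dimensional.
It has two maps
$$\mathrm{pr}:X\to M\quad\mbox{and}\quad
\mathrm{ev}:X\to N,\enskip\mathrm{ev}[\omega,m]=\phi_\omega(m).$$
By~(\ref{equivariance}), the homeomorphisms $\psi_{\omega,m}$ define an
isomorphism between the pull-backs to $X$ of the tangent microbundles of $M$
and~$N$. By the Kister--Mazur theorem, in Holm's version for paracompact
bases~\cite{H}, the bundles $\mathrm{pr}^*TM$ and $\mathrm{ev}^*TN$ are
therefore isomorphic as topological $\R^n$-bundles with zero section.

This isomorphism is a lift of $(\mathrm{pr},\mathrm{ev})$ to the bundle
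$\mathcal{I}\to M\times N$ whose fibre over $(m,m')$ consists of the
homeomorphisms $T_mM\to T_{m'}N$ fixing the origin. The fibre is locally
contractible~\cite{K}, and hence so is the metrisable space~$\mathcal{I}$. Embed
$X$ in a Euclidean space. By Kuratowski's extension theorem
\cite[III.9]{Bo}, the map $X\to\mathcal{I}$ extends over an open
neighbourhood~$U$. Thus $\mathrm{pr}$ and $\mathrm{ev}$ extend over the manifold
$U$ in such a way that the two vector bundles remain topologically isomorphic.
Rational Pontryagin classes are invariant under such isomorphisms~\cite{KS}. So
$t\circ\mathrm{pr}$ and $\tilde t\circ\mathrm{ev}$ are homotopic on $U$, and
hence on~$X$.

A homotopy between them lifts to $\Omega\times N$ and gives, for each $\omega$,
a homotopy $\alpha_\omega$ from $\tilde t$ to $\tilde t\phi_\omega$, with
$\alpha_{\omega\gamma}=\alpha_\omega\gamma$. The map
$\omega\mapsto(\phi_\omega,\alpha_\omega)$ is continuous and equivariant, and
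its image is the required set.
\end{proof}

What remains is surgery theory, for which we refer to~\cite{Wa,KS}. We shall use
one observation twice. Let $\mathcal{E}$ be a generalised cohomology theory and
$F$ a compact manifold. Then
$\mathcal{E}^0(S^1\times F)=\mathcal{E}^0(F)\oplus\mathcal{E}^{-1}(F)$, and the
$d$-fold cover of the circle acts on the second summand as multiplication
by~$d$. Applying this to each circle factor, we find that
\begin{equation}\label{cover}
\begin{array}{l}
\mbox{on a suitable finite cover of $T^k$, a torsion class in
$\mathcal{E}^0(T^k\times F)$}\\
\mbox{becomes the pull-back of its restriction to $F$.}
\end{array}
\end{equation}

\begin{theorem}\label{smooth}
Suppose that $N$ is bi-Lipschitz homeomorphic to $\R^k\times Y$ with $Y$
compact. Then a finite cover of $M$ is homotopy equivalent to $T^k\times Y$. If
$n-k\geq5$, then a finite cover of $M$ is diffeomorphic to $T^k\times F_0$ for
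some closed simply connected smooth manifold~$F_0$.
\end{theorem}

\begin{proof}
Only the last statement remains to be proved. We replace $M$ by finite covers
without changing notation. By Theorems~\ref{withclasses} and~\ref{pontryagin},
there is a homotopy equivalence $(u,\rho):M\to T^k\times N$ such that $\rho$
pulls back the rational Pontryagin classes of $N$ to those of~$M$.

The Whitehead groups of free abelian groups vanish. So Farrell's
theorem~\cite{F} fibres $M$ over a circle, with fibre homotopy equivalent to
$T^{k-1}\times N$. It applies $k$ times in succession, since the manifold being
fibred always has dimension at least~$6$. We arrive at a closed simply connected
submanifold $F\subset N$ of dimension $n-k$, with trivial normal bundle, whose
inclusion is a homotopy equivalence. Thus we have a homotopy equivalence
$$f:M\longrightarrow T^k\times F$$
that preserves rational Pontryagin classes.

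Let $\eta\in[T^k\times F,\mathrm{G}/\Top]$ be its normal invariant. The map
$\mathrm{G}/\Top\to B\Top$ is a rational equivalence, and $B\Top$ is rationally
the product of Eilenberg--Mac\,Lane spaces given by the Pontryagin classes.
Hence $\eta$ is torsion for the Whitney sum structure. By~(\ref{cover}), we may
suppose that it is pulled back from some $\eta_0\in[F,\mathrm{G}/\Top]$.

We now use Shaneson's splitting~\cite{S}. It expresses $L_*(\Z^k)$ as a direct
sum of copies of simply connected surgery groups, one for each coordinate
subtorus $T^j$, included by taking the product with~$T^j$. The surgery
obstruction of $\eta$ vanishes, and it is the product of $T^k$ with the
obstruction of~$\eta_0$. So the latter vanishes too, and $\eta_0$ is the normal
invariant of a homotopy equivalence $f_0:F_0\to F$ from a closed topological
manifold.

The structures $f$ and $\mathrm{id}\times f_0$ have the same normal invariant,
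so they differ by the action of $L_{n+1}(\Z^k)$. This action is trivial. Indeed,
a generator of the summand indexed by $T^j$ is the obstruction of a normal map
to $T^k\times F\times[0,1]$ that is a homeomorphism on the boundary. To obtain
it, take the connected sum of $T^{k-j}\times F\times[0,1]$ with a closed
topological Milnor or Kervaire manifold, and multiply by~$T^j$. It follows that
$M$ is homeomorphic to $T^k\times F_0$.

By the product structure theorem~\cite{KS}, the resulting smooth structure on
$\R^k\times F_0$ is concordant to the product of $\R^k$ with a smooth structure
on~$F_0$. The smooth structure of $M$ then differs from that of $T^k\times F_0$
by an element of the finite group $[T^k\times F_0,\Top/\mathrm{O}]$ whose
restriction to $F_0$ is zero. By~(\ref{cover}), this element vanishes on a
finite cover. Concordant smooth structures are diffeomorphic in these
dimensions.
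\end{proof}

\section{The Cheeger--Gromoll theorem revisited}
To bring in curvature, we use the splitting theorem of Cheeger and Colding
\cite[Theorem~6.64]{CC}. It concerns a pointed Gromov--Hausdorff limit of
complete $n$-manifolds with $\mathrm{Ric}\geq-\epsilon_i$, where
$\epsilon_i\to0$. If such a limit contains a line, then it is isometric to a
product with $\R$, the line being one of the $\R$-factors. As in~\cite{CG1}, we
produce lines from rays by means of deck transformations. These no longer
preserve the metric, but they do preserve a compact family of metrics. The
argument allows a slightly weaker hypothesis than the one in the introduction.

\begin{theorem}\label{ricci}
Let $M$ be a closed $n$-manifold. Suppose there is a constant $L$ such that, for
every $\epsilon>0$, the universal cover of $M$ is $L$-bi-Lipschitz homeomorphic
to a complete Riemannian manifold with $\mathrm{Ric}\geq-\epsilon$. Then
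$\pi_1(M)$ contains $\Z^k$ with finite index for some $k$, and a finite cover of
$M$ is homotopy equivalent to the product of $T^k$ and a finite simply connected
complex. If $n-k\geq5$, then a finite cover of $M$ is diffeomorphic to the
product of $T^k$ and a closed simply connected manifold.
\end{theorem}

\begin{proof}
Call a distance function on $N$ {\em $\epsilon$-admissible\/} if it is
$L$-bi-Lipschitz to the lifted one and makes $N$ isometric to a complete
Riemannian manifold with $\mathrm{Ric}\geq-\epsilon$. Let $\mathcal{D}$ be the
set of locally uniform limits of $\epsilon_i$-admissible distance functions with
$\epsilon_i\to0$. By the Arzel\`a--Ascoli theorem and a diagonal argument,
$\mathcal{D}$ is non-empty and compact. It is evidently invariant under~$\pi$.
Each $d\in\mathcal{D}$ is $L$-bi-Lipschitz to the lifted distance, and $(N,d)$
is a proper geodesic space to which the Cheeger--Colding theorem applies.

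Choose $d\in\mathcal{D}$ and an isometry $(N,d)\cong\R^k\times Y$ with $k$ as
large as possible. This can be done because $k\leq n$. We claim that $Y$ is
compact. If not, it contains a ray~$\sigma$. Let $x_i\in N$ correspond to
$(0,\sigma(i))$, and choose $\gamma_i\in\pi$ so that the points
$\gamma_i^{-1}x_i$ remain bounded. Along a subsequence,
\begin{itemize}
\item the distance functions $\gamma_i^*d$ converge to some $d'\in\mathcal{D}$,
\item the points $\gamma_i^{-1}x_i$ converge in $N$,
\item the pointed spaces $(Y,\sigma(i))$ converge to a space $Y'$ containing a
line~$\ell$.
\end{itemize}
Hence $(N,d')$ is isometric to $\R^k\times Y'$. The Busemann function $b$ of the
line $\{0\}\times\ell$ depends only on the $Y'$-coordinate, so $b^{-1}(0)$ has
the form $\R^k\times Y''$. By the Cheeger--Colding theorem,
$$(N,d')\cong\R\times b^{-1}(0)\cong\R^{k+1}\times Y'',$$
contrary to the choice of~$k$. So $Y$ is compact, and Theorem~\ref{smooth}
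completes the proof.
\end{proof}

In particular, the first and third manifolds of \S\ref{examples} admit no metric
of non-negative Ricci curvature on their universal covers that is bi-Lipschitz
to a lifted metric, invariant or not. For the third, neither the real cohomology
ring nor the Pontryagin classes give any sign of this.

\end{document}
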